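\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\cond}{\operatorname{Cond}}

\newcommand\enu[1]{\smallskip\newline\makebox[6mm][l]{\rm(#1)}}

\begin{document}

\title[Injective factors as group von Neumann algebras]
{Injective factors as von Neumann algebras of locally compact groups}
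\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every injective factor with separable predual, apart from the matrix algebras $M_n(\C)$ with $n\ge2$, is the von Neumann algebra of a second countable totally disconnected locally compact group. In particular, all injective factors of type III$_0$ occur. More generally, every injective von Neumann algebra with separable predual and with no finite or type~I summand is the von Neumann algebra of a semidirect product of $\Q_2^4\times\Q_3^2$ by a countable group. The proof adapts the method by which Laca and Neshveyev computed the type of the KMS-states for the affine semigroup over the natural numbers. A dense group of translations removes one coordinate from the flow of weights, and dilations of that coordinate shift the Radon--Nikodym cocycle. This reduces the problem to boundary actions of $2$-adic Schottky groups, which we control by means of random walks on trivalent graphs.
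\end{abstract}


\maketitle

\section*{Introduction}

Let $G$ be a second countable locally compact group and let $L(G)$ be the von Neumann algebra generated by its left regular representation. It is an old problem to decide which factors are of this form. The algebra $L(G)$ is semifinite if $G$ is unimodular, and also if $G$ is connected~\cite{Dix}, but an example of Godement shows that it can be of type III, see~\cite{Su78}. Blackadar~\cite{Bl} obtained Araki--Woods factors from restricted products of $p$-adic $ax+b$ groups, Sutherland~\cite{Su78} constructed group factors of type III$_\lambda$ for every $\lambda\in[0,1]$, and Boca and Zaharescu~\cite{BZ} studied how the Araki--Woods factor attached to a set of primes depends on that set. For the analogous problem for quantum groups see~\cite{Fi,KS}.

By the classification of injective factors~\cite{Co,Kr,Ha}, these examples cover all injective factors of type III$_\lambda$ with $0<\lambda\le1$. The injective factors of type III$_0$, on the other hand, are classified by arbitrary properly ergodic flows, and to our knowledge only special families of them have been realized. For instance, a factor coming from a restricted product of type I groups is an Araki--Woods factor, so its flow of weights is approximately transitive~\cite{CW85}. We prove that there is in fact no restriction: \emph{every flow, ergodic or not, is the flow of weights of an injective group von Neumann algebra}. Consequently the only injective factors with separable predual that are not group von Neumann algebras are the $M_n(\C)$ with $n\ge2$.

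\smallskip

Our groups have the form $\hat A\rtimes H$, with $A$ abelian and $H$ countable, so that $L(G)=L^\infty(A)\rtimes H$. The difficulty is that the measure on $A$ has to be the Haar measure, and the Radon--Nikodym cocycle has to be the modulus of the automorphisms in $H$. In Section~\ref{sshift} we remove the second constraint, using an idea of Laca and Neshveyev~\cite{LN}. They study an action of $\Q\rtimes\Q^*_+$ on a space with an additive and a multiplicative adelic coordinate. Since the translations are dense, the additive coordinate drops out of the flow of weights, and its only effect is to shift the inverse temperature from $\beta$ to $\beta-1$. We use the same mechanism in the opposite direction. We adjoin a coordinate that is removed by dense translations, and choose its dilations so as to produce any prescribed shift. The outcome is that for a free discrete subgroup $\Gamma\subset\PGL_2(\Q_2)$ and any homomorphism $c\colon\Gamma\to\Z\log2+\Z\log3$, the Mackey range of $c$ over the action of $\Gamma$ on the projective line is the flow of weights of an injective group von Neumann algebra.

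\smallskip

In Section~\ref{sgraphs} we show that these Mackey ranges are very general. Every trivalent graph is a quotient of the Bruhat--Tits tree by a Schottky group~$\Gamma$, and the Mackey range is a space of bounded harmonic functions on that graph. Both facts are classical in spirit, see~\cite{Lu} for the first and~\cite{LS,GKN} for the second. The main point is to build a graph on which the simple random walk, although it is reversible, imitates a given time-dependent matrix-valued random walk on~$\R$ with summable errors.

\smallskip

Section~\ref{smain} contains the main results, Theorems~\ref{tflow} and~\ref{tmain} and Corollary~\ref{cfactor}.

\smallskip

Section~\ref{swalks} supplies the remaining ingredient, namely, that every flow is the Poisson boundary of a matrix-valued random walk. For ergodic flows this goes back to Connes and Woods~\cite{CW89}, see also~\cite{AEG}. We include a proof, since we allow nonergodic flows and need the increments to lie in a given countable group.

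\bigskip

\section{Shifting the Radon--Nikodym cocycle}\label{sshift}

By a \emph{flow} we mean a nonsingular measurable action of $\R$ on a standard $\sigma$-finite measure space $Y$, or equivalently the corresponding action on $L^\infty(Y)$. Suppose a countable group $H$ acts nonsingularly on $(X,\mu)$ and $c\colon H\to\R$ is a homomorphism. Let $H$ act on $X\times\R$ by $h(x,t)=(hx,t+c(h))$ and put
$$
\FF(X,H,c)=L^\infty(X\times\R)^H.
$$
Translations in the variable $t$ make this algebra into a flow, the Mackey range of~$c$. If the action is essentially free and $\mu(h\Omega)=e^{c(h)}\mu(\Omega)$ for all Borel sets~$\Omega$, then $\FF(X,H,c)$ is the flow of weights of $L^\infty(X)\rtimes H$, see~\cite{CT}.

We will also meet ordered spaces of harmonic functions carrying an action of~$\R$. For all these spaces, the symbol $\cong$ denotes a unital $\R$-equivariant linear bijection that is positive and has a positive inverse. Between abelian von Neumann algebras such a map is a normal $*$-isomorphism, hence an isomorphism of flows.

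\smallskip

Put
$$
\Lambda=\{2^m3^n\mid m,n\in\Z\},\qquad D=\log\Lambda.
$$
Then $D$ is a countable dense subgroup of $\R$. Consider the ring $K=\Q_2\times\Q_3$ with modulus $|x|=|x|_2|x|_3$. By weak approximation, $\Q$ is dense in $K$ and $\Q^*$ is dense in $K^*$. Note also that
\begin{equation}\label{emod}
|r|=r^{-1}\quad\text{for}\ \ r\in\Lambda.
\end{equation}

Let $T$ be the Bruhat--Tits tree of $\PGL_2(\Q_2)$. It is $3$-regular, and $\PGL_2(\Q_2)$ acts transitively on its oriented edges. Its boundary $\partial T$ is the projective line over~$\Q_2$, which we equip with the Lebesgue measure class.

Fix a countable free subgroup $\Gamma\subset\PGL_2(\Q_2)$ acting freely on the vertices of~$T$, and a homomorphism $c\colon\Gamma\to D$. Since $\Gamma$ is free, we can lift it to a subgroup of $\GL_2(\Q_2)$. Denote by $B$ the group of upper triangular matrices in $\GL_2(\Q)$, and put
\begin{equation}\label{eH}
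H=\big\{(\gamma,\lambda,b)\in\Gamma\times\Q^*\times B\ \big|\ |\lambda^2\det\gamma|_2\,|\det b|=e^{c(\gamma)}\big\}.
\end{equation}
By \eqref{emod}, the projection $H\to\Gamma\times\Q^*$ is surjective. The countable group $H$ acts on
$$
A=\Q_2^2\times K^2\qquad\text{by}\qquad(\gamma,\lambda,b)(v,w)=(\lambda\gamma v,bw),
$$
and by definition $(\gamma,\lambda,b)$ multiplies the Haar measure of $A$ by $e^{c(\gamma)}$. Using the dual action on $\hat A\cong\Q_2^4\times\Q_3^2$, we define
$$
G(\Gamma,c)=\hat A\rtimes H,
$$
where $H$ has the discrete topology. This is a second countable totally disconnected locally compact group.

\begin{proposition}\label{pshift}
For $G=G(\Gamma,c)$ we have:
\enu{i} the flow of weights of $L(G)$ is isomorphic to $\FF(\partial T,\Gamma,c)$;
\enu{ii} $L(G)$ is injective;
\enu{iii} $L(G)$ has no finite or type I direct summand.
\end{proposition}

\begin{proof}
The Fourier transform gives $L(G)\cong L^\infty(A)\rtimes H$. The action of $H$ on $A$ is faithful, because $\Gamma$ contains no nontrivial scalars. It is linear on each of the $p$-adic vector spaces making up $A$, so the fixed point set of a nontrivial element has measure zero. Thus the action is essentially free, and the flow of weights is $\FF(A,H,c)$, where we regard $c$ as a homomorphism on $H$.

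\smallskip

(i) Write $w=(y,z)$ and let $F(v,y,z,t)$ be an $H$-invariant function in $L^\infty(A\times\R)$. The group $H$ contains the transformations
\begin{equation}\label{eshear}
(v,y,z)\mapsto(v,y+az,z),\qquad a\in\Q,
\end{equation}
and they do not change $t$. By density and weak$^*$ continuity, $F$ is invariant under these transformations for all $a\in K$. Almost every $z$ is invertible, so $F$ does not depend on $y$.

Next, for $\lambda,\mu\in\Q^*$ the element $(e,\lambda,\operatorname{diag}(|\lambda|_2^2\mu^{-1},\mu))$ lies in $H$ by~\eqref{emod}. Hence $F(\lambda v,\mu z,t)=F(v,z,t)$. Again by density, this holds for all $\lambda\in\Q_2^*$ and $\mu\in K^*$. Therefore $F$ depends only on $t$ and on the line $[v]\in\partial T$. On such functions $H$ acts through the surjection $H\to\Gamma$. It follows that $\FF(A,H,c)=\FF(\partial T,\Gamma,c)$.

\smallskip

(ii) It suffices to check that the action of $H$ on $A$ is amenable~\cite{Zi,AD}. Fix a vertex $o$ of $T$ and a $\Gamma$-equivariant map from the set of vertices to $\Gamma$. For $\xi\in\partial T$, let $m_n(\xi)$ be the image under this map of the uniform measure on the first $n$ vertices of the ray from $o$ to $\xi$. Then
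$$
\|\gamma m_n(\xi)-m_n(\gamma\xi)\|_1\le 2d(o,\gamma o)/n.
$$
Take the product of $m_n([v])$ with the uniform measure on the $n$th set of a F\o lner sequence in the solvable group $\Q^*\times B$. Push it forward under a map $\Gamma\times\Q^*\times B\to H$ that commutes with left translations by $H$. We obtain probability measures $m'_n(x)$ on $H$, depending measurably on $x=(v,w)\in A$, such that $\|hm_n'(x)-m'_n(hx)\|_1\to0$ for every $h\in H$. So the action is amenable.

\smallskip

(iii) As the action is essentially free, a finite summand would give a nonzero finite $H$-invariant measure that is absolutely continuous with respect to the Haar measure. Its density would be invariant under~\eqref{eshear}, hence independent of $y$, and so could not be integrable. A type I summand would give a wandering set of positive measure. But the transformations~\eqref{eshear} with $a=6^n$ converge to the identity, so every set of positive measure meets some of its images under them in a set of positive measure.
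\end{proof}

\bigskip

\section{Boundary actions and random walks on graphs}\label{sgraphs}

A \emph{matrix-valued walk} $Q$ consists of nonempty finite sets $E_0,E_1,\dots$ and, for every $k\ge0$ and $s\in E_k$, a probability measure $Q_k(s)$ on $E_{k+1}\times D$. It defines unital positive operators $Q_k\colon L^\infty(E_{k+1}\times\R)\to L^\infty(E_k\times\R)$ by
$$
(Q_ku)(s,t)=\sum_{s',r}Q_k(s)(s',r)\,u(s',t+r).
$$
Denote by $\HH(Q)$ the space of bounded sequences $(u_k)_k$ such that $u_k=Q_ku_{k+1}$ for all $k$, with the pointwise order and the action of $\R$ by translations. We say that $Q$ is \emph{finite} if $E_0$ is a single point, all the measures $Q_k(s)$ have finite support, and every point of $E_{k+1}$ is reached from some point of $E_k$ with positive probability.

The following stability property is standard.

\begin{lemma}\label{lperturb}
Let $Q$ and $Q'$ be matrix-valued walks on the same sets $E_k$, and put $\varepsilon_k=\max_s\|Q_k(s)-Q'_k(s)\|_1$. If $\sum_k\varepsilon_k<\infty$, then $\HH(Q)\cong\HH(Q')$.
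\end{lemma}

\begin{proof}
For $u\in\HH(Q)$ put $u'_k=\lim_lQ'_k\cdots Q'_{l-1}u_l$. The terms with indices $l$ and $l+1$ differ by at most $\varepsilon_l\|u\|$ in norm. So the limit exists, $u'\in\HH(Q')$ and $\|u_k'-u_k\|\to0$. The map $u\mapsto u'$ is unital, positive and equivariant, and so is the map in the other direction obtained by exchanging $Q$ and $Q'$. They are inverse to each other, since the operators $Q_k$ and $Q_k'$ are contractions and therefore a harmonic sequence whose norms tend to zero vanishes.
\end{proof}

Let $\GG$ be a connected locally finite graph, possibly with loops and multiple edges. An oriented edge $e$ goes from $e^-$ to $e^+$, and $\bar e$ is the opposite edge. A \emph{weight} is a $D$-valued function $\omega$ on the oriented edges such that $\omega(\bar e)=-\omega(e)$. Denote by $\HH(\GG,\omega)$ the space of bounded families of functions $u(v,\cdot)\in L^\infty(\R)$, indexed by the vertices, such that
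\begin{equation}\label{eharm}
u(v,t)=\frac1{\deg v}\sum_{e^-=v}u(e^+,t+\omega(e)).
\end{equation}

\begin{proposition}\label{pschottky}
Assume $\GG$ is infinite and all its vertices have degree at most~$3$. Then for every weight $\omega$ there exist $\Gamma$ and $c$ as in Section~\ref{sshift} such that $\FF(\partial T,\Gamma,c)\cong\HH(\GG,\omega)$.
\end{proposition}

\begin{proof}
Join each vertex $v$ to $3-\deg v$ new vertices, put a loop at each new vertex, and give all new edges weight zero. At a new vertex $p$ attached to $v$, equation~\eqref{eharm} says that $u(p,\cdot)=u(v,\cdot)$. The equation at $v$ then reduces to the original one. So $\HH(\GG,\omega)$ does not change, and we may assume that $\GG$ is $3$-regular.

\smallskip

Choose a spanning tree $S$ of $\GG$ and embed it into $T$. At every vertex of $S$, match the oriented edges $e$ of $\GG$ that start there and are not in $S$ with the oriented edges of $T$ that start there and are not in $S$. Denote by $\tilde e$ the edge matched with $e$, and by $T_e$ the half-tree that it points into. The vertex set of $T$ is the disjoint union of $S$ and the sets $T_e$.

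Choose $\gamma_e\in\PGL_2(\Q_2)$ mapping the opposite of the edge matched with $\bar e$ to $\tilde e$. We can do this so that $\gamma_{\bar e}=\gamma_e^{-1}$. Then $\gamma_e$ maps the complement of $T_{\bar e}$ onto $T_e$. Hence a nonempty reduced word $\gamma_{e_1}\cdots\gamma_{e_n}$ maps $S$ into $T_{e_1}$. It follows that the group $\Gamma$ generated by the elements $\gamma_e$ is free, and that the sets $\gamma S$, $\gamma\in\Gamma$, are pairwise disjoint. They cover all vertices, because for $v\in T_e$ the vertex $\gamma_e^{-1}v$ is closer to $S$ than $v$ is. Thus $\Gamma$ acts freely on the vertices. Since $\tilde e$ joins $e^-$ to $\gamma_ee^+$, the quotient graph $\Gamma\backslash T$ is $\GG$.

\smallskip

Lift $\omega$ to $T$ and choose a $D$-valued function $\phi$ on the vertices of $T$ such that $\phi(e^-)-\phi(e^+)=\omega(e)$. Then $c(\gamma)=\phi(\gamma v)-\phi(v)$ does not depend on $v$ and defines a homomorphism $c\colon\Gamma\to D$.

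Let $\nu_v$ be the hitting distribution on $\partial T$ of the simple random walk started at $v$. These measures lie in the Lebesgue class, and the Poisson transform is an order isomorphism of $L^\infty(\partial T)$ onto the space of bounded harmonic functions on~$T$, see~\cite{Ca}. By pairing with $L^1(\R)$ we see that
$$
F\mapsto\tilde u,\qquad\tilde u(v,t)=\int_{\partial T}F(\xi,t)\,d\nu_v(\xi),
$$
is an order isomorphism of $L^\infty(\partial T\times\R)$ onto the space of bounded harmonic functions on $T$ with values in $L^\infty(\R)$. We have $F\in\FF(\partial T,\Gamma,c)$ if and only if $\tilde u(\gamma v,t+c(\gamma))=\tilde u(v,t)$ for all $\gamma$. This means that
$$
u(v,t)=\tilde u(v,t+\phi(v))
$$
depends only on $t$ and the image of $v$ in $\GG$. Finally, $\tilde u$ is harmonic if and only if $u$ satisfies~\eqref{eharm}.
\end{proof}

To construct suitable graphs we need an estimate for finite electrical networks, for which we refer to~\cite[Chapter~2]{LP}. Give every edge resistance one, and denote by $\cond(x,Z)$ the effective conductance between a vertex $x$ and a set $Z\not\ni x$. An excursion of the simple random walk from $x$ meets $Z$ with probability $\cond(x,Z)/\deg x$. By considering the first excursion that meets $Z\cup Z'$, we get
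\begin{equation}\label{eescape}
\mathbb P_x(\text{the walk hits }Z\text{ before }Z')\le\frac{\cond(x,Z)}{\cond(x,Z')}
\end{equation}
for disjoint nonempty sets $Z$ and $Z'$ not containing $x$.

\begin{proposition}\label{pgraph}
For every finite matrix-valued walk $Q$ there exist an infinite connected graph $\GG$ with all degrees at most $3$ and a weight $\omega$ such that $\HH(\GG,\omega)\cong\HH(Q)$.
\end{proposition}

\begin{proof}
We proceed in four steps.

\smallskip

\emph{Step 1. Splitting the states.} We define finite sets $C_k$ and surjections $\pi\colon C_k\to E_k$ by induction, starting with $C_0=E_0$. Given $C_k$, put
$$
n_k=|C_k|,\qquad R_k=2^kn_k^2.
$$
If $N_k\ge\max\{2,R_k\}$ is a sufficiently large power of $2$, then for every $s\in E_k$ we can choose a list
$$
(\sigma(s,i),r(s,i))\in E_{k+1}\times D,\qquad1\le i\le N_k,
$$
that contains every point of the support of $Q_k(s)$ and whose empirical measure $Q'_k(s)$ satisfies $\|Q'_k(s)-Q_k(s)\|_1\le2^{-k}$. Put
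$$
C_{k+1}=\{(\sigma(s,i),i)\mid s\in E_k,\ 1\le i\le N_k\},
$$
and let $\pi$ be the projection onto the first coordinate. It is surjective, because $Q$ is finite.

For $a\in C_k$ and $1\le i\le N_k$, we say that there is a \emph{link} from $a$ to $(\sigma(\pi(a),i),i)$ with label $r(\pi(a),i)$. Exactly $N_k$ links start at each $a\in C_k$. At least one and at most $n_k$ links end at each $a'\in C_{k+1}$, since the second coordinate of $a'$ determines~$i$.

Let $Q''_k(a)$ be the distribution of the endpoint and the label of a uniformly chosen link starting at $a$. It depends only on $\pi(a)$, so every element of $\HH(Q'')$ factors through $\pi$. Therefore, by Lemma~\ref{lperturb},
\begin{equation}\label{esplit}
\HH(Q'')\cong\HH(Q')\cong\HH(Q).
\end{equation}

\smallskip

\emph{Step 2. The graph.} The elements of the sets $C_k$ will be vertices of $\GG$. We add three kinds of pieces.
\begin{itemize}
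\item[(a)] Every $a\in C_k$ is the root of a full binary tree with $N_k$ leaves, one for each link starting at $a$. We call it the \emph{crown} of $a$.
\item[(b)] If $j$ links end at $a'\in C_{k+1}$, we attach to $a'$ a path $a',p_1,\dots,p_j$, and assign one of the vertices $p_1,\dots,p_j$ to each of these links. We call this path the \emph{stem} of $a'$.
\item[(c)] Every link from $a\in C_k$ to $a'$ is represented by a path of length $R_k$, going from its leaf in the crown of $a$ to its vertex in the stem of $a'$.
\end{itemize}
The first edge of a link, oriented forwards, gets the label of the link as its weight. The edges other than these and their opposites get weight zero. The resulting graph $\GG$ is infinite and connected, and all degrees are at most $3$.

\smallskip

\emph{Step 3. Reduction to a matrix-valued walk.} Let $\GG_k$ be the finite subgraph consisting of $C_0$, the crowns and links starting at $C_0,\dots,C_{k-1}$, and the stems of $C_1,\dots,C_k$. It is attached to the rest of $\GG$ only along $C_k$. Hence the simple random walk started in $\GG_k$ hits $C_k$ almost surely. Denote by $X_k\in C_k$ the first point hit, and by $W_k$ the total weight of the edges traversed until then. Let $\tilde Q_k(a)$ be the distribution of $(X_{k+1},W_{k+1})$ for the walk started at $a\in C_k$.

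If $u\in\HH(\GG,\omega)$, then by optional stopping the restrictions $u_k$ of $u$ to $C_k\times\R$ form an element of $\HH(\tilde Q)$, and
$$
u(v,t)=\mathbb E_v\,u_k(X_k,t+W_k)\quad\text{for}\ \ v\in\GG_k.
$$
Conversely, let $(u_k)_k\in\HH(\tilde Q)$. By the strong Markov property the right hand side of this formula does not depend on $k$, and it satisfies~\eqref{eharm} at every vertex of $\GG_k\setminus C_k$. So it defines an element of $\HH(\GG,\omega)$. Thus
\begin{equation}\label{ehit}
\HH(\GG,\omega)\cong\HH(\tilde Q).
\end{equation}

\smallskip

\emph{Step 4. Comparison of $\tilde Q$ and $Q''$.} Let $k\ge1$ and start the walk at $a\in C_k$. First run it until it reaches the far end of a link starting or ending at $a$. Regard these far ends as distinct terminal vertices. Then this part of the walk takes place in a finite tree, formed by the crown of $a$, the stem of $a$ and the adjacent links.

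Let $Z$ be the set of far ends of the incoming links, and $Z'$ the set of far ends of the outgoing ones. Contracting the stem gives $\cond(a,Z)\le n_{k-1}/R_{k-1}$. The effective resistance between $a$ and $Z'$ is less than $\sum_{j\ge1}2^{-j}+R_k/N_k\le2$. By~\eqref{eescape}, the walk stops in $Z$ with probability at most
$$
2n_{k-1}/R_{k-1}\le2^{2-k}.
$$
By symmetry, all points of $Z'$ are equally likely. Since the walk has moved in a tree, on arrival at such a point its total weight is the label of the corresponding link.

Suppose the walk has arrived in this way at a vertex $p$ of the stem of $a'\in C_{k+1}$. Run it further, until it reaches either $a'$ or the set $Z''$ of initial vertices of the links ending at $a'$. This part of the walk again takes place in a finite tree, and
$$
\cond(p,Z'')\le n_k/R_k,\qquad\cond(p,\{a'\})\ge1/n_k.
$$
By~\eqref{eescape}, it stops in $Z''$ with probability at most $n_k^2/R_k=2^{-k}$. Otherwise it stops at $a'$, this is its first visit to $C_{k+1}$, and the total weight of the second part is zero.

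We conclude that $\tilde Q_k(a)\ge(1-5\cdot2^{-k})Q''_k(a)$, so
$$
\|\tilde Q_k(a)-Q''_k(a)\|_1\le10\cdot2^{-k}.
$$
By Lemma~\ref{lperturb} we have $\HH(\tilde Q)\cong\HH(Q'')$. Together with \eqref{esplit} and \eqref{ehit} this proves the proposition.
\end{proof}

\bigskip

\section{Injective group von Neumann algebras}\label{smain}

We can now combine the preceding results.

\begin{theorem}\label{tflow}
For every flow there exists a countable group $H$ of automorphisms of $\Q_2^4\times\Q_3^2$ such that the von Neumann algebra of $(\Q_2^4\times\Q_3^2)\rtimes H$ is injective, has no finite or type I summand, and has the given flow as its flow of weights.
\end{theorem}

\begin{proof}
Let the flow act on $Y$. By Theorem~\ref{twalk} below, there is a finite matrix-valued walk $Q$ with $\HH(Q)\cong L^\infty(Y)$. Propositions~\ref{pgraph} and~\ref{pschottky} give a weighted graph $(\GG,\omega)$ and a pair $(\Gamma,c)$ such that
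$$
\FF(\partial T,\Gamma,c)\cong\HH(\GG,\omega)\cong\HH(Q)\cong L^\infty(Y).
$$
The composition is an equivariant unital order isomorphism of abelian von Neumann algebras, hence an isomorphism of flows. By Proposition~\ref{pshift}, the group $G(\Gamma,c)$ has the required properties.
\end{proof}

Recall that two injective factors with separable preduals, each of type II$_\infty$ or~III, are isomorphic if their flows of weights are isomorphic. This is the classification theorem of Connes~\cite{Co}, Krieger~\cite{Kr} and Haagerup~\cite{Ha}.

\begin{theorem}\label{tmain}
Let $M$ be a nonzero injective von Neumann algebra with separable predual and with no finite or type I direct summand. Then $M\cong L(G)$ for a group of the form $G=(\Q_2^4\times\Q_3^2)\rtimes H$, with $H$ countable and discrete.
\end{theorem}

\begin{proof}
Let $G$ be the group given by Theorem~\ref{tflow} for the flow of weights of $M$. If $M$ is a factor, this flow is ergodic. Then $L(G)$ is a factor as well, and the classification theorem applies directly.

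In general, the center of a von Neumann algebra is the fixed point algebra of its flow of weights. So the isomorphism of flows identifies the centers of $M$ and $L(G)$, and we decompose both algebras into direct integrals of factors $M_x$ and $L(G)_x$ over this common center. The crossed product by the modular group and the dual action decompose accordingly~\cite{Su77}. By uniqueness of the ergodic decomposition, $M_x$ and $L(G)_x$ have isomorphic flows of weights for almost all~$x$. Almost all these factors are injective~\cite{Co} and of type II$_\infty$ or III. Hence $M_x\cong L(G)_x$ for almost all $x$. Direct integrals over a standard measure space whose fibers are almost everywhere isomorphic are themselves isomorphic~\cite[Section~IV.8]{Ta}, so $M\cong L(G)$.
\end{proof}

\begin{corollary}\label{cfactor}
For an injective factor $M$ with separable predual the following conditions are equivalent:
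\enu{i} $M\cong L(G)$ for a locally compact group $G$;
\enu{ii} $M\cong L(G)$ for a second countable totally disconnected locally compact group~$G$;
\enu{iii} $M$ is not isomorphic to $M_n(\C)$ for any $n\ge2$.
\end{corollary}

\begin{proof}
If $L(G)$ is finite dimensional, then $G$ is finite, and the trivial representation gives a one-dimensional summand. So (i) implies (iii). Clearly (ii) implies~(i).

Assume (iii). For $M=\C$ take the trivial group. If $M$ is of type I$_\infty$, take $G=\Q_2\rtimes\Q_2^*$, for which $L(G)\cong L^\infty(\Q_2)\rtimes\Q_2^*\cong B(L^2(\Q_2^*))$. If $M$ is of type II$_1$, take the discrete amenable ICC group $\Q\rtimes\Q^*_+$ and apply~\cite{Co}. All other cases are covered by Theorem~\ref{tmain}.
\end{proof}

\begin{remark}\mbox{\ }
\enu{i} The flow of weights of an Araki--Woods factor is approximately transitive, and a finite measure preserving flow with this property has zero entropy~\cite{CW85}. Applying Theorem~\ref{tflow} to an ergodic flow of positive entropy, we get an injective group factor that is not an infinite tensor product of type I factors.
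\enu{ii} The groups that we construct map onto free groups of infinite rank. So they are neither amenable nor compactly generated, and $L(G)$ is injective only because the boundary action is amenable. We do not know which flows of weights are possible for group factors if $G$ is required to be amenable or compactly generated.
\end{remark}

\bigskip

\section{Flows as boundaries of matrix-valued walks}\label{swalks}

This section uses only the definitions of $\FF(X,H,c)$ and $\HH(Q)$, and none of the results above. We need the Mackey range also for a measurable cocycle $c\colon\RR\to\R$ of a countable nonsingular equivalence relation $\RR$ on $X$. It is the algebra $\FF(X,\RR,c)$ of functions $F\in L^\infty(X\times\R)$ such that
$$
F(x',t+c(x',x))=F(x,t)\quad\text{for}\ \ (x',x)\in\RR.
$$
Up to isomorphism, this flow does not change if we replace $c$ by a cohomologous cocycle, or restrict $\RR$ to a subset that meets almost every class.

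\begin{theorem}\label{twalk}
For every flow $\theta$ on a space $Y$ there exists a finite matrix-valued walk $Q$ such that $\HH(Q)\cong L^\infty(Y)$.
\end{theorem}

\begin{proof}
We first realize $\theta$ as a Mackey range over a measure preserving hyperfinite relation, and then approximate the cocycle.

\smallskip

\emph{Step 1.} We may assume that the measure on $Y$ is finite. Let $\Z$ act on a probability space $W_1$ freely, ergodically and with type III$_1$. Let $W_2=\{0,1\}^{D\times\Z}$ be the Bernoulli shift of the discrete group $D\times\Z$. The abelian group $J=D\times\Z\times\Z$ acts essentially freely on $Y\times W_1\times W_2$ by
$$
(d,i,j)(y,w_1,w_2)=(\theta_{-d}y,\,iw_1,\,(d,j)w_2).
$$
Let $\tilde X=Y\times W_1\times W_2\times\R$ be the Maharam extension of this action, with its invariant $\sigma$-finite measure, and put $c(d,i,j)=d$.

The subgroup $\{(0,0,j)\}$ acts only on $W_2$, and it does so ergodically. The subgroup $\{(0,i,0)\}$ acts only on $W_1\times\R$, again ergodically, because the action on $W_1$ has type III$_1$. Hence $\FF(\tilde X,J,c)$ consists of the functions on $Y\times\R$ that are invariant under $(y,t)\mapsto(\theta_{-d}y,t+d)$ for all $d\in D$, and so for all $d\in\R$. These are the functions of the form $F(\theta_ty)$, with $F\in L^\infty(Y)$. Thus $\FF(\tilde X,J,c)\cong L^\infty(Y)$.

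The subset $X=Y\times W_1\times W_2\times[0,1]$ has finite measure and meets almost every orbit. The restriction $\RR$ of the orbit equivalence relation to $X$ is measure preserving, it has infinite classes, and it is hyperfinite~\cite{CFW}. By Dye's theorem~\cite{Dy}, such a relation is determined by its algebra of invariant sets. So we may assume that
$$
X=X_0\times\{0,1\}^{\{1,2,\dots\}}
$$
with the product of a probability measure on $X_0$ and the fair coin measure, and that two points $x=(z,x_1,x_2,\dots)$ and $x'$ are equivalent when they differ in only finitely many of the digits $x_i$. We have a cocycle $c$ on this relation with $\FF(X,\RR,c)\cong L^\infty(Y)$.

\smallskip

\emph{Step 2.} Denote by $x^{[n]}$ the point obtained from $x$ by replacing its first $n$ digits by zeros. Choose an increasing sequence of finite partitions $\PP_n$ of $X_0$ into sets of positive measure that generates the measure algebra. For a sequence $0=l_0<l_1<\dots$, to be specified shortly, put
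$$
\psi_k(x)=c(x^{[l_k]},x^{[l_{k-1}]}),\qquad k\ge1.
$$
The function $\psi_k$ depends only on $z$ and the digits $x_i$ with $i>l_{k-1}$. By the cocycle identity,
$$
c(x',x)=\sum_{k\ge1}\big(\psi_k(x)-\psi_k(x')\big)\quad\text{for}\ \ (x',x)\in\RR,
$$
where only finitely many terms are nonzero.

Let $E_0$ be a point and let $s_0\colon X\to E_0$ be the constant map. For $k\ge1$ put $E_k=\PP_{l_k}\times\{0,1\}^{l_k-l_{k-1}}$. Let $s_k(x)\in E_k$ consist of the cell of $\PP_{l_k}$ containing $z$ and the digits $x_i$ with $l_{k-1}<i\le l_k$. Then $(s_k)_k$ is a Markov chain generating the measure algebra of $X$, and all its states have positive probability.

Take $l_1=1$. Once $l_k$ is chosen, $\psi_k$ is determined. We then take $l_{k+1}$ so large that there is a $D$-valued function $f_k=f_k(s_k,s_{k+1})$ with $|\psi_k-f_k|<2^{-k}$ outside a set of measure $2^{-k}$. Put $f_0=0$. By the Borel--Cantelli lemma, $\sum_{k\ge1}(\psi_k-f_k)$ converges almost everywhere. Hence $c$ is cohomologous to
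$$
c'(x',x)=\sum_{k\ge0}\big(f_k(x)-f_k(x')\big).
$$

\smallskip

\emph{Step 3.} Let $Q_k(s)$ be the conditional distribution of $(s_{k+1},f_k)$ given $s_k=s$. This defines a finite matrix-valued walk $Q$. Put $\Sigma_k=\sum_{j<k}f_j$. If $x$ and $x'$ differ only in the first $l_{k-1}$ digits, then $c'(x',x)=\Sigma_k(x)-\Sigma_k(x')$. Therefore a function $F\in L^\infty(X\times\R)$ belongs to $\FF(X,\RR,c')$ if and only if, for every $k\ge1$, it is a function of
\begin{equation}\label{etail}
t+\Sigma_k(x)\quad\text{and}\quad s_k(x),\,s_{k+1}(x),\dots.
\end{equation}

For such an $F$, the Markov property shows that its conditional expectation given $t$ and $s_0,\dots,s_k$ has the form $u_k(s_k,t+\Sigma_k)$, with $u_k\in L^\infty(E_k\times\R)$. The martingale identity for these conditional expectations is exactly $u_k=Q_ku_{k+1}$. Conversely, if $(u_k)_k\in\HH(Q)$, then $u_k(s_k,t+\Sigma_k)$ is a bounded martingale. Its limit is a function of the variables~\eqref{etail} for every $k$, so it belongs to $\FF(X,\RR,c')$. By the martingale convergence theorem these two maps are inverse to each other. They are unital, positive and equivariant, whence
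\[
\HH(Q)\cong\FF(X,\RR,c')\cong\FF(X,\RR,c)\cong L^\infty(Y).\qedhere
\]
\end{proof}

\bigskip

\end{document}
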